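\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\p}{\partial}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\ini}{\mathrm{in}}\newcommand{\act}{\mathrm{act}}\newcommand{\hi}{\mathrm{hi}}
\newcommand{\cB}{\mathcal B}\newcommand{\cT}{\mathcal T}\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}\newcommand{\cA}{\mathcal A}\newcommand{\cG}{\mathcal G}
\newcommand{\step}[1]{\par\smallskip\noindent\underline{#1}\ }

\begin{document}
\title[Nonlinear echo chains]{On echo chains and generic blow-up in the nonlinear Boussinesq equations near Couette flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
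\begin{abstract}
We study the 2D Boussinesq equations with viscosity and without thermal diffusion near Couette flow. Small perturbations are known to scatter if they are smoother than Gevrey $3$, and echo chains in a simplified linearization around traveling waves have suggested that this exponent is optimal. We prove its optimality for the full nonlinear equations. Arbitrarily small Gevrey $3$ data, of suitably small radius, exhibit norm inflation. In every class below Gevrey $3$, a generic initial temperature leads to blow-up in infinite time: in coordinates moving with the shear, Sobolev norms of temperature and vorticity are unbounded.
\end{abstract}
\keywords{Boussinesq equations, partial dissipation, echoes, nonlinear instability}
\subjclass[2020]{35Q35, 76E30, 35B40}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and Main Results}

The subject of this article is the long-time behavior of a viscous fluid whose temperature is transported without diffusion:
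\begin{equation}\label{eq:B}
\begin{gathered}
\p_tv+v\cdot\nabla v+\nabla P=\nu\Delta v+\theta e_2,\qquad \p_t\theta+v\cdot\nabla\theta=0,\\
\nabla\cdot v=0,\qquad (t,x,y)\in(0,\infty)\times\T\times\R .
\end{gathered}
\end{equation}
We write $v=(y,0)+u$ with $u=(-\p_y\psi,\p_x\psi)$ and $\omega=\Delta\psi$. A circle marks functions in coordinates moving with the shear, so that $\theta^\circ(t,z,y)=\theta(t,z+ty,y)$. For Schwartz data $\psi_\ini,\theta_\ini$ there is a unique global smooth solution, depending continuously on the data. This follows as in \cite{Chae,HouLi}, since the Couette flow has bounded gradient. In the linearization around Couette flow $\theta^\circ$ is constant in time. We ask whether it stays bounded in the nonlinear problem.

Masmoudi, Said-Houari and Zhao \cite[Theorem 1.2]{MSZ} answered this for very smooth data. Let $U$ be the $x$-average of $u_1$ and set
\[
\Phi(t,y)=\int_0^tU(\tau,y)\,d\tau,\qquad \Theta(t,z,y)=\theta^\circ(t,z+\Phi(t,y),y).
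\]
Let $\nu=1$, $\frac13<s\le1$, $\lambda>0$, and consider data which are small in the Gevrey norm $\|e^{\lambda|\xi|^s}\hat{\,\cdot\,}\|_{L^2}$, have mean zero, and are small in certain weighted $L^1$ norms. They show that $\Theta(t)$ converges in a Gevrey space and that the velocity is damped. In particular,
\begin{equation}\label{eq:MSZ}
\sup_{t\ge0}\big(\|\Theta(t)\|_{H^{110}}+\jb t^2\|\omega_{\neq}(t)\|_{L^2}\big)<\infty .
\end{equation}
They derive the exponent $\frac13$ from a toy model and leave its optimality to future work.

Zillinger \cite{Z} gave evidence for optimality at the linear level. He linearized \eqref{eq:B} around a small traveling wave with temperature $g\sin(x-ty)$, and dropped an advection term and the $x$-averages. For the resulting system he proved Gevrey $3$ stability, norm inflation, and blow-up in infinite time which is compatible with damping of the velocity. The mechanism is the following:
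\begin{itemize}
\item A temperature mode $(k,\eta)$ drives a velocity which peaks at the time $\eta/k$.
\item This velocity moves the wave and creates the mode $(k-1,\eta)$, amplified by a factor of order $\eta/k^3$.
\item The new mode peaks in turn. The resulting \emph{echo chain} amplifies by $\exp(c\eta^{1/3})$, mostly at times $t\approx\eta^{2/3}$.
\end{itemize}
We know of no corresponding nonlinear result for \eqref{eq:B}. The growth results of \cite{KPY} concern the unsheared coordinates and a different mechanism.

Nonlinear echo chains have been constructed for other equations. For the Euler equations, Deng and Masmoudi \cite{DM} proved norm inflation in finite time, just below the Gevrey class of the stability theorem \cite{BM}. They list growth as $t\to\infty$ and genericity as open questions. For the Vlasov--Poisson equations see Bedrossian \cite{Bed} and Luo \cite{Luo}, who constructs a Gevrey $3$ solution with both blow-up in infinite time and Landau damping. Zhao and Zi \cite{ZZ} treat the weakly collisional case.

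\subsection{Regular Solutions}
The works just cited follow one chain on a specially prepared, very smooth background. We show instead that essentially every solution of bounded Sobolev regularity can play the role of the traveling wave. We fix $\nu>0$ and a Schwartz function $\psi_\ini$, for instance $\psi_\ini=0$, and define
\[
\cB_M=\Big\{\theta_\ini\text{ Schwartz}:\ \sup_{t\ge0}\|\theta^\circ(t)\|_{H^{100}}\le M\Big\}.
\]
For a continuous function $\Lambda\ge0$ let $\cG_\Lambda$ be the Fr\'echet space of real functions $\theta$ of mean zero with
\[
\|\jb\xi^je^{\Lambda(|\xi|)}\p_\eta^i\hat\theta\|_{L^2}<\infty\quad\text{for all }i,j\ge0,\qquad \xi=(k,\eta).
\]

\subsection{Main Results}
\begin{theorem}[Norm inflation and generic blow-up]\label{thm:main}
Consider the nonlinear equations \eqref{eq:B}.
\begin{enumerate}
\item Let $\theta_\ini\in\cB_M$ attain its supremum at exactly one point. Then there are $c,C,C_j>0$ such that for every large $T$ there is a Schwartz function $\vartheta$ of mean zero with
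\[
\operatorname{supp}\hat\vartheta\subset\{|\xi|\le CT^{3/2}\},\qquad \|y^j\vartheta\|_{L^2}\le C_jT^{Cj}e^{-c\sqrt T}\quad(j\ge0),
\]
for which the solution with initial temperature $\theta_\ini+\vartheta$ satisfies \[\sup_{t\le T}\|\theta^\circ(t)\|_{H^{100}}>M.\]
\item For every $\epsilon>0$ there are $\lambda>0$ and a Schwartz function $\theta_\ini$ of mean zero with
\[
\|e^{\lambda|\xi|^{1/3}}\hat\theta_\ini\|_{L^2}\le\epsilon,\qquad \sup_{t\ge0}\|\theta^\circ(t)\|_{H^{100}}>\epsilon^{-1}.
\]
\item Let $\Lambda(r)=o(r^{1/3})$ as $r\to\infty$. Then for all $\theta_\ini$ in a dense $G_\delta$ subset of $\cG_\Lambda$ the bound \eqref{eq:MSZ} fails, and
\begin{gather*}
\limsup_{t\to\infty}\|\theta^\circ(t)\|_{H^{100}}=\limsup_{t\to\infty}\|\omega^\circ(t)\|_{H^{110}}=\infty,\\
\limsup_{t\to\infty}t^{-N/440}\|\theta^\circ(t)\|_{H^N}=\infty\quad\text{for all }N\ge110 .
\end{gather*}
\end{enumerate}
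\end{theorem}

We add some comments.
\begin{itemize}
\item Take $\psi_\ini=0$ and $\Lambda(r)=\lambda r^s$. Small elements of $\cG_\Lambda$ satisfy the mean and localization hypotheses of \cite{MSZ}. Hence the conclusion of that theorem is false for every $s<\frac13$, even generically. The Gevrey exponent $3$ is sharp.
\item Compared with \cite{Z}, the equations are neither linearized nor simplified, no smallness is assumed, and blow-up is generic.
\item We do not show that the velocity of the solutions in (3) is damped, as it is for the linear solutions of \cite{Z}. We also do not decide stability for $s=\frac13$ with fixed radius and small amplitude. The Sobolev indices have not been optimized.
\end{itemize}

The proof never compares a nonlinear solution with a linear one. The difference of the solutions with data $\theta_\ini\pm\vartheta$ solves an exact linear equation. If both solutions are regular, we show that its dual equation amplifies a space of final data of dimension $\gtrsim T^{6/5}$ by $e^{c\sqrt T}$, provided that $O(T^{11/10})$ linear conditions hold. These conditions switch off the parts of the dynamics which are not perturbative. The Borsuk--Ulam theorem then meets the conditions and aligns $\vartheta$ with the dual solution.

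Several tools are borrowed. Removing the mean flow by a change of coordinates goes back to \cite{BM}. A recurrence between critical times appears in \cite{DM,Z}. Our lower bound is a discrete Carleman estimate with simple characteristic roots, in the spirit of \cite{Cal}. Baire's theorem was used in \cite{Hani} to pass from instability to unbounded orbits.

\subsection{Outline of the Article}
\begin{itemize}
\item In Section \ref{sec:reg} we prove decay for regular solutions and derive the dual equation.
\item In Section \ref{sec:upper} we prove upper bounds for the dual equation and show that growth, once achieved, persists down to $t=0$.
\item In Section \ref{sec:echo} we show that echo chains produce such growth, and prove Theorem \ref{thm:main}.
\end{itemize}

\subsection{Notation}
We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and inner product of $L^2$. The Fourier transform is unitary, and integrals in $\xi$ include the sum over $k$. By $F_k(y)$ we denote the Fourier coefficients in the periodic variable, and $F_{\neq}=F-F_0$. Further,
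\begin{gather*}
\{F,G\}=F_zG_y-F_yG_z,\qquad \nabla_t=(\p_z,\p_y-t\p_z),\qquad \Delta_t=\nabla_t\cdot\nabla_t,\\
p=k^2+(\eta-kt)^2,\qquad \|F\|_W=\|\jb\xi^{20}\hat F\|_{L^1}.
\end{gather*}
For functions of $y$ alone, $\|\cdot\|_W$ uses the one-dimensional transform. Implicit constants may depend on $\nu$, $M$, $\psi_\ini$ and $\theta_\ini$. They never depend on $T$, on the perturbation $\vartheta$, or on the dual solution.

\section{Regular Solutions and a Dual Equation}\label{sec:reg}

In coordinates moving with the shear the equations read
\[
\p_t\theta^\circ+\{\psi^\circ,\theta^\circ\}=0,\qquad
\p_t\omega^\circ+\{\psi^\circ,\omega^\circ\}=\nu\Delta_t\omega^\circ+\p_z\theta^\circ,\qquad \Delta_t\psi^\circ=\omega^\circ .
\]
The mean flow solves $\p_tU-\nu U_{yy}=-R_y$ with $R=(u_1u_2)_0$. We often use the elementary inequalities
\begin{equation}\label{eq:orr}
|k|\jb t\lesssim\jb\xi\sqrt p,\qquad \int_t^\tau p\ge\tfrac16(\tau-t)(p(t)+p(\tau))\quad(t\le\tau).
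\end{equation}

\subsection{Decay Estimates}
\begin{lemma}\label{lem:decay}
Let $N\ge100$. The following statements hold on any interval $[0,T]$, uniformly in $T$ and for $\theta_\ini$ in bounded subsets of the Schwartz space.
\begin{enumerate}
\item If $\|\theta^\circ\|_{H^N}\le M\jb t^{1/4}$, then $\|\omega^\circ\|_{H^{N-1}}\lesssim1$.
\item If $\|\omega^\circ\|_{H^{N-1}}\le M$, then $\|\theta^\circ\|_{H^{N-10}}+\|\Phi_y\|_{H^{N-4}}\lesssim1$ and
\[
\jb t\,\|\jb\eta^{N-7}\hat U\|_{L^1}+\jb t^{3/2}\|\eta\jb\eta^{N-7}\hat U\|_{L^1}\lesssim1 .
\]
\item If $\|\theta^\circ\|_{H^{100}}\le M$, then $\jb t^2\|\omega^\circ_{\neq}\|_{H^{85}}+\jb t^4\|\psi^\circ_{\neq}\|_{H^{83}}+\jb t^7\|R\|_{W^{80,1}}\lesssim1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We omit the circles.
\step{Part (1):} Let $E_j=\|\omega\|_{H^j}^2$, $D_j=\|\nabla_t\omega\|_{H^j}$ and $D_{-1}=0$. In the $H^j$ energy estimate, the terms from $u\cdot\nabla_t\omega$ with no derivative on $u$ vanish. For $1\le|\beta|\le j$ we have $\|\p^\beta u_{\neq}\|_{L^\infty}\lesssim D_j$ and, since $U_y=-\omega_0$, also $\|\p^\beta U\|_{L^\infty}\lesssim E_j^{1/2}$. Moreover $U$ acts only on $\omega_{\neq}$, and $\|\omega_{\neq}\|_{H^j}\le D_j$. So the remaining terms are $O(D_jD_{j-1}E_j^{1/2})$. Using \eqref{eq:orr} for the buoyancy term, we get
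\begin{equation}\label{eq:Ej}
E_j'+\nu D_j^2\lesssim\min\big(\|\theta\|_{H^j}^2,\jb t^{-2}\|\theta\|_{H^{j+1}}^2\big)+D_{j-1}^2E_j .
\end{equation}
By induction on $j\le N-1$, $E_j$ is bounded and $D_j\in L^2_t$.

\step{Part (2):} By \eqref{eq:orr}, $\|\psi_{\neq}\|_{H^{N-3}}\lesssim\jb t^{-2}$ and $\|R\|_{W^{N-3,1}}\lesssim\jb t^{-3}$. Since $U(0)=-\p_y(\psi_\ini)_0$, Duhamel's formula gives
\begin{equation}\label{eq:Phi}
|\hat U|\lesssim|\eta|\jb\eta^{3-N}\big(e^{-\nu t\eta^2/2}+\jb t^{-2}\big),\qquad
\nu|\eta\hat\Phi|\le|\widehat{(\psi_\ini)_0}|+\int_0^t|\hat R|\,d\tau .
\end{equation}
This proves the bounds on $U$ and $\Phi$. The gradient of the field transporting $\theta$ is thus $O(\jb t^{-3/2})$ in $W^{N-10,\infty}$, so $\theta$ is bounded in $H^{N-10}$.

\step{Part (3):} By (1) and (2), $(\p_t-\nu\Delta_t)\omega_{\neq}$ is bounded in $H^{93}$. By \eqref{eq:orr}, for $k\ne0$ and $\tau\le t$,
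\[
e^{-\nu\int_\tau^tp}\lesssim\jb\xi^4\big(1+(t-\tau)\jb t^2\big)^{-2}.
\]
Duhamel's formula yields the bound on $\omega_{\neq}$, and \eqref{eq:orr} yields the other two.
\end{proof}

In the situation of (3), $\Theta$ is bounded in $H^{80}$. It is transported by the stream function $\psi^\circ_{\neq}(t,z+\Phi,y)$, which is $O(\jb t^{-4})$ in $H^{80}$. Hence for $t\le t'\le T$ and all $j$,
\begin{equation}\label{eq:profile}
\|\Theta(t)-\Theta(t')\|_{H^{70}}\lesssim\jb t^{-3},\qquad \|\jb y^j\Theta\|\lesssim_j1,\qquad \|\jb{y/T}^j\omega\|\lesssim_j T^{1/2}.
\end{equation}
The last bound is the weighted $L^2$ estimate for $\omega$, in which derivatives of the weight cost only $O(1/T)$. If $\theta_\ini\in\cB_M$, the flow and its inverse converge uniformly. Then $\Theta(t)$ has a limit $\theta_\infty$, which is the composition of $\theta_\ini$ with a homeomorphism. In particular, \emph{if $\theta_\ini$ attains its supremum at exactly one point, then $\p_z\theta_\infty\not\equiv0$.}

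\begin{lemma}\label{lem:MSZ}
If \eqref{eq:MSZ} holds, then $\theta^\circ$ is bounded in $H^{100}$.
\end{lemma}
\begin{proof}
Suppose that $\theta^\circ$ is bounded in $H^j$ for some $j\le99$, which is true for $j=0$. By \eqref{eq:Ej}, $D_{j-1}\in L^2_t$ and $E_j\lesssim\jb t$. The Moser inequality for $L^2(\T)$-valued functions of $y$ gives
\[
\|R\|_{H^j}\lesssim\|u_{\neq}\|_{L^\infty_yL^2_x}\|u^\circ_{\neq}\|_{H^j}\lesssim\|\omega_{\neq}\|E_j^{1/2}\lesssim\jb t^{-3/2}.
\]
The second inequality in \eqref{eq:Phi} holds for every solution, so $\Phi_y$ is bounded in $H^j$. Therefore $\theta^\circ=\Theta(t,z-\Phi,y)$ is bounded in $H^{j+1}$.
\end{proof}

\subsection{The Dual Equation}
From now on $\theta_\ini$ is as in Theorem \ref{thm:main}(1), $\Phi$ and $\theta_\infty$ belong to its solution, and $T$ is large. We call $\vartheta$ \emph{admissible} if
\begin{itemize}
\item $\vartheta$ lies in a fixed bounded subset of the Schwartz space and $\|\vartheta\|\le e^{-T^{9/20}}$,
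\item both solutions $\theta^\pm$ with data $\theta_\ini\pm\vartheta$ satisfy $\|(\theta^\pm)^\circ\|_{H^{100}}\le M$ on $[0,T]$.
\end{itemize}
For admissible $\vartheta$ we use the coordinates
\[
z=x-ty-\tilde\Phi(t,y),\qquad \tilde\Phi=-\frac12\int_t^T(U^++U^-)\,d\tau,\qquad h=\p_y\tilde\Phi .
\]
In them the Laplacian is $\Delta_h=\p_z^2+(\p_y-(t+h)\p_z)^2$, and the bracket keeps its form. Let $g,\Omega,\Psi$ be the averages of $\theta^\pm,\omega^\pm,\psi^\pm_{\neq}$ over the two signs, in these coordinates. All these coefficients are \emph{even} in $\vartheta$. Let $G(z,y)=\theta_\infty(z-\Phi(T,y),y)$.

\begin{lemma}\label{lem:coeff}
For $0\le t\le T$ and all $j$,
\begin{gather*}
\jb t^4\|\Psi\|_W+\jb t^2\|\Omega_{\neq}\|_W+\jb t^{3/2}\|\p_y\Omega_0\|_W+\jb t^{1/2}\|h\|_W+\|\jb yg\|_{H^{30}}\lesssim1,\\
\|\jb{y/T}^j(g,\Omega,\Psi)\|_{W^{3,\infty}}\lesssim_jT .
\end{gather*}
In particular $|\hat g|\lesssim\jb\xi^{-30}$. For $t\ge T/2$ also $|\hat g-\hat G|\lesssim T^{-3/10}\jb\xi^{-30}$.
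\end{lemma}
\begin{proof}
All bounds but the last follow from Lemma \ref{lem:decay}, \eqref{eq:profile} and the interpolation inequality $\|\rho F\|_{H^m}^2\lesssim\|\rho^2F\|\|F\|_{H^{2m}}$ for the weights $\rho$ in question. For $\Psi$ we also use that $\Delta^{-1}$ has an exponentially decaying kernel on nonzero modes.

Since $\|\nabla\theta\|_{L^\infty}+\|\nabla u\|_{L^\infty}\lesssim\jb t$, the $L^2$ distance of $(\theta^\pm,u^\pm)$ from $(\theta,u)$ is at most $e^{C\jb t^2}\|\vartheta\|$. By interpolation, for $t\le T^{1/5}$ this distance is $O(T^{-10})$ in $H^{75}$ in coordinates moving with the shear. For later times we use the decay of $R$, and obtain $\int_0^T\|R^\pm-R\|_{W^{70,1}}\,dt\lesssim T^{-6/5}$. Duhamel's formula gives
\[
|\hat\Phi^\pm-\hat\Phi|\lesssim T^{-6/5}\min(T|\eta|,|\eta|^{-1})\jb\eta^{-70},\quad\text{so}\quad\|\Phi^\pm-\Phi\|_{W^{65,\infty}}\lesssim T^{-1}.
\]
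With \eqref{eq:profile}, applied from the time $T^{1/5}$ on, we get $\|\Theta^\pm(t)-\theta_\infty\|_{H^{60}}\lesssim T^{-3/5}$ for $t\ge T/2$. Now $g$ is the average of $\Theta^\pm(t,z+\tilde\Phi-\Phi^\pm,y)$, and $\tilde\Phi-\Phi^\pm=-\Phi(T)+O(T^{-1})$ in $W^{65,\infty}$. Hence $\|g-G\|_{H^{60}}\lesssim T^{-3/5}$, and we interpolate once more.
\end{proof}

The differences $\delta\theta=\theta^+-\theta^-$, $\delta\omega$ and $\delta\psi$ solve exactly
\[
\p_t\delta\theta+\{\Psi,\delta\theta\}+\{\delta\psi,g\}=0,\qquad
\p_t\delta\omega+\{\Psi,\delta\omega\}+\{\delta\psi,\Omega\}=\nu\Delta_h\delta\omega+\p_z\delta\theta .
\]
The \emph{dual equation} has the real unknowns $f$, $\chi=\chi_{\neq}$ and $w=w(t,y)$:
\begin{equation}\label{eq:dual}
\begin{aligned}
\p_tf+\{\Psi,f\}&=\p_z\chi,\\
\p_t\chi+\nu\Delta_h\chi&=-\{\Psi,\chi\}_{\neq}-\Psi_zw+\Delta_h^{-1}\big(\{g,f\}+\{\Omega,\chi\}+\Omega_zw\big)_{\neq},\\
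\p_tw+\nu w_{yy}&=(g_zf+\Omega_z\chi)_0-\p_y^2(\Psi_z\chi)_0 .
\end{aligned}
\end{equation}
We solve it backward in time from $(f,\chi,w)(T)=(a,0,0)$. We always assume that
\[
\operatorname{supp}\hat a\subset\{T\le|\xi|\le T^2\},\qquad \|\jb y^ja\|\lesssim_j\|a\| .
\]
The solution lies in $C([0,T];H^{10})$, is linear in $a$, and is even and continuous in $\vartheta$. Using $\delta\omega_0=-\p_y\delta U$, $\{F,F'\}_0=\p_y(F_zF')_0$ and integration by parts, one checks that $(\delta\theta,f)+(\delta\omega_{\neq},\chi)+(\delta U,w)$ is constant in time. If $\varphi$ denotes $f(0)$ in the coordinates $(x,y)$, this gives
\begin{equation}\label{eq:duality}
(\delta\theta^\circ(T),a)=2(\vartheta,\varphi).
\end{equation}

\section{Upper Bounds and Persistence}\label{sec:upper}

In the dual equation each mode of $f$ changes essentially only once, at its own critical time. This section makes that precise.

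\subsection{Time and Frequency Regimes}
Let $t_1$ be a large constant and $t\in[t_1,T]$. For $k\neq0$ we define
\begin{gather*}
t_\xi=\frac\eta k,\qquad \sigma=t_\xi-t,\qquad \ell=\frac{t_\xi}{4|k|},\qquad J_\xi=\{t:|\sigma|<\ell\},\\
\gamma=\frac{\jb\xi}{|k|^3},\qquad Q=\frac{\gamma}{\jb\sigma^2}+t^{-5/4}\frac{\jb\xi}{\jb\xi+t^2}.
\end{gather*}
We call $J_\xi$ the \emph{resonant interval}. It is empty if $t_\xi\le0$, and by convention if $k=0$. A mode is \emph{active} at time $t$ if $t\ge s_\xi:=\max(t_1,\jb\xi^{2/5})$. We split $f=f_\act+f_\hi$ into the active modes and the rest.

\begin{lemma}\label{lem:elem}
Let $k,k'\ne0$, and let a prime denote evaluation at $\xi'=(k',\eta')$.
\begin{enumerate}
\item If $t\in J_\xi$, then $|\eta-kt|<t/3$ and $\gamma\approx t/k^2\approx t^3/\jb\xi^2$.
\item If $t\in J_{\xi'}$, $k\ne k'$ and $|\eta-\eta'|\le t/3$, then $t\notin J_\xi$ and $\gamma'\jb\sigma^{-2}\lesssim t^{-1}$.
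\item For $t_0\ge t_1$, $\|Q\|_{L^2(t\ge t_0,\,|\sigma|\ge\ell/2)}\lesssim t_0^{-1/2}$ and $\|Q\|_{L^2(t\ge t_0)}\lesssim\gamma+t_0^{-3/4}$.
\item $Q\lesssim\min(t,\jb\xi,t^{-2}\jb\xi^3)$. If $2\jb\xi\ge t^{5/2}$, then $\gamma\jb\sigma^{-2}\lesssim t^{-2}$ and $Q\approx t^{-5/4}$.
\item $Q'/|k'|\lesssim\jb{\xi-\xi'}^3(1+p/p')\,Q/|k|$ and $p/p'\lesssim t^2\jb{\xi-\xi'}^2$. If $k=k'$, the factor $t^2$ can be omitted.
\end{enumerate}
\end{lemma}
\begin{proof}
Parts (1) and (5) follow from the definitions. In (2), $|\eta-kt|>|k-k'|t/3$, so $|\sigma|\ge t/(6|k'|)$. In (3), if $t_\xi\ge t_0/2$, then $\gamma\approx\ell^2/t_\xi$ and hence $\gamma\jb\ell^{-3/2}\lesssim t_\xi^{-1/2}$. Otherwise $|\sigma|\gtrsim t+|t_\xi|$ and $\gamma\jb\sigma^{-2}\lesssim1/t$. For (4) we use $\gamma\jb\sigma^{-2}=\jb\xi/(|k|p)$ and \eqref{eq:orr}. Distinguishing $|\sigma|\ge t$ and $|\sigma|<t$ also shows $\gamma\jb\sigma^{-2}\lesssim\jb\xi^{-1}+t^3\jb\xi^{-2}$.
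\end{proof}

Let $\mu:[t_1,T]\to(0,1]$ be continuous and nondecreasing with $\mu(T)=1$. Our basic norm ignores the resonant intervals:
\begin{gather*}
f^\sharp(\xi)=\max\Big(|\hat a(\xi)|,\ \sup_{t\in[s_\xi,T]\setminus J_\xi}\mu(t)|\hat f(t,\xi)|\Big),\\
X_\mu=\|f^\sharp\|+\sup_{t_1\le t\le T}\mu(t)\|f_\hi(t)\| .
\end{gather*}
We write $X_1$ if $\mu\equiv1$. With $\cT=\{\Psi,f\}$ we further set
\[
Z=\frac{\mu k\hat\chi}Q,\qquad Z^\sharp(\xi)=\|Z(\cdot,\xi)\|_{L^2(t_1,T)},\qquad
\cT^\sharp_{t_0}(\xi)=\int_{t_0}^T1_{t\ge s_\xi}\,\mu|\hat\cT|\,dt,
\]
where $Z=0$ for $k=0$. For $\max(s_\xi,t_0)\le t\le t'\le T$ the first equation in \eqref{eq:dual} gives
\begin{equation}\label{eq:basic}
\mu(t)|\hat f(t,\xi)-\hat f(t',\xi)|\le\Big\|\frac{\mu(t)}{\mu(\cdot)}Q\Big\|_{L^2(t,t')}Z^\sharp(\xi)+\cT^\sharp_{t_0}(\xi).
\end{equation}
We take $t'$ to be the right endpoint of $J_\xi$, or $T$ if that is smaller. It follows that active modes satisfy
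\begin{equation}\label{eq:point}
\mu|\hat f|\lesssim F^\sharp+1_{J_\xi}(t)\gamma Z^\sharp,\qquad F^\sharp:=f^\sharp+\cT^\sharp_{t_1}+t_1^{-1/2}Z^\sharp .
\end{equation}
Finally, we define $\cR$ by writing the second equation in \eqref{eq:dual} as
\begin{equation}\label{eq:chi}
\p_t\chi+\nu\Delta_t\chi=\Delta_t^{-1}\{g,f\}_{\neq}+\cR,
\end{equation}
and measure right-hand sides by $[S]_{t_0}=\|\mu k\hat S/(pQ)\|_{L^2((t_0,T)\times\{k\ne0\})}$.

\subsection{The Main Estimate}
For small $k$, the interaction of a mode with the average $g_0$ need not be small. We remove it by linear conditions. Fix $K$ large and $\delta_0$ small. The set
\[
\{\alpha\beta:\ \|\jb y\alpha\|_{H^{29}(\R)}\le C,\ \|\beta\|_{H^1(\R)}\le1\}
\]
is precompact in $H^{3/4}(\R)$, where $C$ is chosen so that $\alpha=\p_yg_0(t)$ is allowed. Let $\mathcal N$ be a finite $\delta_0$-net of it. We require
\begin{equation}\label{C1}\tag{C1}
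e^{-ik\tau y}f_k(\tau)\perp\mathcal N\qquad\text{for }1\le|k|\le K,\quad \tau\in(T-\delta_0\Z)\cap[0,T].
\end{equation}
These are $O(T)$ linear conditions on $a$.

\begin{prop}\label{prop:upper}
There are $K$ and $\delta_0$ such that the following holds for all large $t_1$, with constants independent of $t_1$ and $\mu$. If \eqref{C1} holds, then for $t_0\in[t_1,T]$,
\[
\|Z^\sharp\|+\|F^\sharp\|+\|t^{-2}\mu w\|_{L^2(t_1,T;H^{-1})}\lesssim X_\mu,\qquad
\|\cT^\sharp_{t_0}\|+[\cR]_{t_0}\lesssim t_0^{-1/2}X_\mu,
\]
and
\begin{equation}\label{eq:hi}
\|f_\hi(t_0)\|^2=\int_{t_0<s_\xi\le T}|\hat f(s_\xi,\xi)|^2\,d\xi+O\big(t_0^{-1/2}\mu(t_0)^{-2}X_\mu^2\big).
\end{equation}
\end{prop}

\begin{proof}
Let $X=X_\mu$, $Y=X+\|Z^\sharp\|+\|\cT^\sharp_{t_1}\|<\infty$ and $\varpi(\xi)=\jb\xi^{-10}$. By \eqref{eq:point},
\[
\mu\|f\|\lesssim tY,\qquad \mu\|f\|_{H^{-1}}\lesssim Y .
\]

\step{The transport term:} The bracket of modes $\xi-\xi'$ and $\xi'$ has a symbol bounded by $|\xi-\xi'|\min(\jb\xi,\jb{\xi'})$. Active modes satisfy $\jb\xi\le t^{5/2}$, and resonant modes satisfy $\jb\xi\gamma\lesssim t^2$. Thus \eqref{eq:point} and Lemma \ref{lem:coeff} give
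\begin{equation}\label{eq:transp}
\mu\|\cT_\act\|+\mu\|\{\Psi,f_\act\}\|\lesssim t^{-3/2}Y,\qquad \|\cT^\sharp_{t_0}\|\lesssim t_0^{-1/2}Y .
\end{equation}

\step{The average $w$:} Lemma \ref{lem:elem}(4) shows $\mu\|\p_z\chi\|_{H^{-3}}\lesssim t^{-2}\|Z\|$ and $\mu\|\chi\|_{H^{-1}}\lesssim\|Z\|$. Also $\mu\|\cT\|_{H^{-3}}\lesssim t^{-4}Y$ and $\|a\|_{H^{-3}}\le T^{-3}X$. Integrating from $T$ we get $\mu\|f\|_{H^{-3}}\lesssim t^{-3/2}Y$. So the source $S$ of the equation for $w$ satisfies
\[
\mu\|S\|_{H^{-3}}\lesssim t^{-3/2}Y+t^{-2}\|Z(t)\|,
\]
which is $O(Y)$ in both $L^1_t$ and $L^2_t$. By Duhamel's formula, the part $|\eta|\le1$ of $\mu w$ is $O(Y)$ in $L^\infty L^2$, and the remaining part is $O(Y)$ in $L^2H^{-1}$. Hence
\begin{equation}\label{eq:w}
\|t^{-2}\mu w\|_{L^2(t_0,T;H^{-1})}\lesssim t_0^{-3/2}Y .
\end{equation}

\step{Interaction with $g_{\neq}$:} The integrand in $[\Delta_t^{-1}\{g_{\neq},f\}]_{t_1}$ is bounded by
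\[
\frac{\gamma\jb\sigma^{-2}}Q\,\jb\sigma^{-2}\int_{k'\neq k}\jb{\xi-\xi'}^{-29}\mu|\hat f(\xi')|\,d\xi',
\]
where the first factor is at most $1$. We consider the three parts of $f$.
\begin{itemize}
\item The part $F^\sharp$ in \eqref{eq:point} contributes $O(\|F^\sharp\|)$, since $\jb\sigma^{-2}\in L^2_t$.
\item The resonant part is $O(t^{-1}\varpi*Z^\sharp)$. For $|\eta-\eta'|\le t/3$ this is Lemma \ref{lem:elem}(2). Otherwise we use the decay of the kernel and $\gamma'\lesssim t$.
\item The part $f_\hi$ is $O(t^{-3/4}\varpi*\mu|\hat f_\hi|)$. For $2\jb\xi\ge t^{5/2}$ this is Lemma \ref{lem:elem}(4). Otherwise $|\xi-\xi'|\gtrsim t^{5/2}$.
\end{itemize}
The total is $O(X+t_1^{-1/2}Y)$.

\step{Interaction with $g_0$:} Here $\{g_0,f\}=-\p_yg_0\,\p_zf$. Since $\jb\xi\jb\sigma\ge|k|t$, we have to estimate
\[
t^{-1}\jb\sigma^{-1}\mu\,|\widehat{\p_yg_0\,f}|\quad\text{in }L^2_{t,\xi}.
\]
On $J_\xi$ we have $\gamma/t\approx k^{-2}$. By \eqref{eq:point}, the modes $|k|>K$ therefore contribute $O((K^{-2}+t_1^{-1/2})Y)$.

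For $|k|\le K$ let $\tau\in[t,t+\delta_0)$ be a time from \eqref{C1}, and split $f(t)=f(\tau)+(f(t)-f(\tau))$. By \eqref{C1} and duality,
\[
\|\jb\sigma^{-1}\widehat{\p_yg_0(t)f_k(\tau)}\|\le C_K\delta_0\|\jb\sigma^{-3/4}\hat f_k(\tau)\| .
\]
As $\jb\sigma^{-3/4}\in L^2_t$, this term contributes $O(C_K\delta_0Y)$, again by \eqref{eq:point}. Multiplication by $\p_yg_0$ is bounded for the weight $\jb\sigma^{-1}$. Using $Q\lesssim t$ and $\jb\xi\lesssim Kt\jb\sigma$, the increment satisfies
\[
t^{-1}\mu(t)\big\|1_{1\le|k|\le K}\jb\sigma^{-1}(\hat f(t)-\hat f(\tau))\big\|\lesssim\int_t^\tau\big(\|Z\|+Kt^{-3}Y\big).
\]
This is also $O(C_K\delta_0Y)$ in $L^2_t$. Altogether,
\begin{equation}\label{eq:force}
[\Delta_t^{-1}\{g,f\}_{\neq}]_{t_1}\lesssim X+(t_1^{-1/2}+K^{-2}+C_K\delta_0)Y .
\end{equation}
We will choose the parameters so that the last bracket is at most $1$.

\step{The remainder:} We have
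\[
\Delta_h-\Delta_t=-2h\p_z(\p_y-t\p_z)-h_y\p_z+h^2\p_z^2 .
\]
This operator preserves $k$. By Lemma \ref{lem:elem}(5), $(\Delta_h-\Delta_t)\Delta_t^{-1}$ has norm $O(t^{-1/2})$ on $L^2_\xi$ with either weight $|k|/(pQ)$ or $|k|/(p^2Q)$. A Neumann series inverts $\Delta_h$. It follows that $(\Delta_h-\Delta_t)\chi$ and $(\Delta_h^{-1}-\Delta_t^{-1})\{g,f\}_{\neq}$ contribute $O(t_0^{-1/2}Y)$ to $[\cR]_{t_0}$.

Next we use Lemma \ref{lem:elem}(5) and $\jb\xi/p\lesssim t$. At a fixed time, the terms $\{\Psi,\chi\}$, $\Delta_h^{-1}\{\Omega_{\neq},\chi\}$ and $\Delta_h^{-1}\{\Omega_0,\chi\}$ are bounded in the weighted norm by $\|Z(t)\|$ times, respectively,
\[
t^{-4}\cdot t\cdot t^2,\qquad t^{-2}\sup\jb\xi p^{-2}\cdot p\lesssim t^{-1},\qquad t^{-3/2}.
\]
Since $|k|/(pQ)\le k^2/\jb\xi$, the terms containing $w$ are $O(t^{-2}\mu\|w\|_{H^{-1}})$. With \eqref{eq:w} we conclude $[\cR]_{t_0}\lesssim t_0^{-1/2}Y$.

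\step{Closing the estimate:} For fixed $\xi$, Duhamel's formula for \eqref{eq:chi} expresses $Z$ through the weighted right-hand side. By \eqref{eq:orr} and the monotonicity of $\mu$, the kernel is bounded by
\[
C\,p(\tau)\jb{\tau-t}^2e^{-\nu(\tau-t)(p(t)+p(\tau))/6},\qquad\tau\ge t .
\]
As $p\ge1$ and $p(\tau)\lesssim\jb{\tau-t}^2p(t)$, its integrals in $t$ and in $\tau$ are bounded. Schur's test shows that $\|Z^\sharp\|$ is bounded by a multiple of the right-hand side of \eqref{eq:force}. With \eqref{eq:transp}, the same is true for $Y$. Choosing first $K$, then $\delta_0$, then $t_1$, we get $Y\lesssim X$.

\step{High frequencies:} The term $\cT$ conserves $\|f\|^2$. We subtract from this energy identity the identities for $|\hat f(t,\xi)|^2$, integrated over the active times. The error term in \eqref{eq:hi} then equals
\[
-2\int_{t_0}^T\big((\p_z\chi,f_\hi)+(\cT,f_\act)\big)\,dt,\qquad (\cT,f_\act)=-(\{\Psi,f_\act\},f_\hi).
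\]
We bound it by Lemma \ref{lem:elem}(4) and \eqref{eq:transp}.
\end{proof}

\subsection{Persistence of Lower Bounds}
We now show that $X_1$ is still visible at time $0$, and at frequencies $O(T^{3/2})$. To exclude cancellation at small times we impose further conditions. Let $L=T^{11/10}$, and partition $\T\times[-L,L]$ into rectangles with sides comparable to a small constant $\delta_1$. We require
\begin{equation}\label{C2}\tag{C2}
f(t_1)\text{ has mean zero on each of these rectangles.}
\end{equation}
These are $O(T^{11/10})$ linear conditions on $a$.

\begin{prop}\label{prop:persist}
There are constants $t_1,\delta_1,C$ and finite-dimensional spaces $\cV_T$ of real Schwartz functions of mean zero with the following properties. Each $\vartheta\in\cV_T$ has Fourier support in $\{|\xi|\le CT^{3/2}\}$ and satisfies $\|y^j\vartheta\|\lesssim_jT^{Cj}\|\vartheta\|$. If \eqref{C1} and \eqref{C2} hold, then the orthogonal projection $P$ onto $\cV_T$ satisfies
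\[
X_1\lesssim\|P\varphi\|+\|a\| .
\]
\end{prop}

\begin{proof}
Let $\mu\equiv1$ and $X=X_1$. We may assume that $\|a\|/X$ is smaller than any given constant.

\step{Reaching the time $t_1$:} If $t\in[s_\xi,T]\setminus J_\xi$, then one of $[t,T]$ and $[s_\xi,t]$ is disjoint from $J_\xi$. By \eqref{eq:basic} and Lemma \ref{lem:elem}(3), for $s_\xi\le T$,
\[
f^\sharp(\xi)\le|\hat a(\xi)|+|\hat f(s_\xi,\xi)|+Ct_1^{-1/2}Z^\sharp(\xi)+\cT^\sharp_{t_1}(\xi).
\]
By \eqref{eq:hi}, both $\int_{s_\xi\le T}|\hat f(s_\xi,\xi)|^2\,d\xi$ and $\sup_t\|f_\hi\|^2$ are at most $\|f(t_1)\|^2+Ct_1^{-1/2}X^2$. Hence for large $t_1$,
\begin{equation}\label{eq:t1}
X\le C_0\|f(t_1)\|,
\end{equation}
with $C_0$ independent of $t_1$.

\step{Localization in frequency:} Let $B$ be a large constant and consider the multiplier $m=\jb\xi^2/(B^2T^3+\jb\xi^2)$. It satisfies $|m-m'|\jb{\xi'}\lesssim\jb{\xi-\xi'}^4m'$. So the commutator with $\{\Psi,\cdot\}$ is $O(t^{-4}\|mf\|)$, and Gronwall's inequality gives
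\[
\|mf(t_1)\|^2\lesssim\|a\|^2+\int_{t_1}^T\!\!\int m^2Q|Z||\hat f|\,d\xi\,dt .
\]
Inactive modes contribute $O(t_1^{-3/4}X^2)$. For active modes we use \eqref{eq:point}. If $J_\xi$ meets $[t_1,T]$, then $m\gamma\lesssim B^{-2}$ by Lemma \ref{lem:elem}(1). Therefore
\[
\|m^2Q(1+\gamma1_{J_\xi})\|_{L^2(t_1,T)}\lesssim B^{-2}+t_1^{-1/2}
\]
uniformly in $\xi$. By \eqref{eq:t1} we can fix $t_1$ and $B$ such that
\begin{equation}\label{eq:m}
\|mf(t_1)\|\le\tfrac14\|f(t_1)\| .
\end{equation}
From now on constants may depend on $t_1$ and $B$.

\step{Small times:} By Proposition \ref{prop:upper} there is $t'\in[t_1+\frac12,t_1+1]$ at which $\|f\|+\|\chi\|+\|w\|_{H^{-1}}\lesssim X$. On $[0,t']$ the last two equations in \eqref{eq:dual} are uniformly parabolic in the backward direction. The energy estimate for $\|f\|^2+\|\chi\|^2+\|w\|_{H^{-1}}^2$ bounds this quantity by $CX^2$, and also gives $\chi\in L^2H^1$ and $w\in L^2L^2$. The right-hand side of the equation for $\chi$ then lies in $L^2L^2$, so $\|\chi\|_{L^2(0,t_1;H^2)}\lesssim X$. Solving the equation for $f$ along characteristics, we obtain
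\begin{equation}\label{eq:small}
\varphi=\mathcal Uf(t_1)+r,\qquad \|r\|_{H^1}\lesssim X .
\end{equation}
Here $\mathcal U$ is the composition with an area-preserving diffeomorphism. It is unitary on $L^2$, and $\mathcal U^{\pm1}$ are bounded on $H^1$.

\step{Localization in $y$:} So far we know that $f$, $\chi$ and $w$ are $O(T^2X)$ in $L^\infty L^2$, $L^2L^2$ and $L^2H^{-1}$ on $[0,T]$, respectively. Let $\rho=\jb{y/T}^j$. Every term on the right of the equation for $\chi$ contains one of $g,\Omega,\Psi$. By Lemma \ref{lem:coeff} and the exponential decay of the kernel of $\Delta_h^{-1}$, its product with $\rho$ is $O_j(T^CX)$ in $L^2H^{-1}$, with $C$ independent of $j$. Since $|\rho'|\lesssim_j\rho/T$, the $L^2$ estimates for $\rho\chi$ and then for $\rho f$ give
\begin{equation}\label{eq:loc}
\|\rho\,\p_z\chi\|_{L^2L^2}+\|\rho f\|_{L^\infty L^2}\lesssim_jT^CX,
\end{equation}
with a larger $C$ which is still independent of $j$.

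\step{Conclusion:} By \eqref{C2}, Poincar\'e's inequality and \eqref{eq:loc} with $j$ large,
\[
\|f(t_1)\|_{H^{-1}}\lesssim\delta_1\|f(t_1)\|+\|1_{|y|>L}f(t_1)\|\lesssim(\delta_1+T^{-1})X .
\]
We test \eqref{eq:small} with $\mathcal Uf(t_1)$ and use \eqref{eq:t1}. For small $\delta_1$ this gives $\|\varphi\|\ge\frac34\|f(t_1)\|$. Moreover, $\varphi-\mathcal Umf(t_1)$ is $O(T^{3/2}X)$ in $H^1$. With \eqref{eq:m}, for a large constant $C'$,
\[
\|1_{|\xi|\le C'T^{3/2}}\hat\varphi\|\ge\tfrac14\|f(t_1)\|\gtrsim X .
\]
Choose a real $\beta\in C_c^\infty(0,1)$, symmetric about $\frac12$, with $\|\beta\|=1$ and $\int\beta\ge\frac12$. Let $\epsilon=T^{-C''}$. Consider the cells $\{k\}\times(l\epsilon,(l+1)\epsilon)$, $l\in\Z$, which meet $\{|\xi|\le C'T^{3/2}\}$, and on each of them the function $\epsilon^{-1/2}\beta(\eta/\epsilon-l)$. Let $\cV_T$ consist of the real functions whose Fourier transform lies in the span of these orthonormal functions. It has the stated properties. By Poincar\'e's inequality on each cell,
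\[
\|P\varphi\|\ge\tfrac12\|1_{|\xi|\le C'T^{3/2}}\hat\varphi\|-C\epsilon\|y\varphi\| .
\]
By \eqref{eq:loc}, the last term is negligible if $C''$ is large.
\end{proof}

\section{Echo Chains and Blow-up}\label{sec:echo}

The remaining ingredient is the following lower bound. We write $n=\sqrt T$.

\begin{prop}\label{prop:growth}
There are $c>0$ and spaces $\cA_T$ of final data, independent of $\vartheta$ and with $\dim\cA_T\gtrsim T^{6/5}$, such that for every admissible $\vartheta$ and every $a\in\cA_T$ satisfying \eqref{C1},
\[
X_1\ge e^{cn}\|a\| .
\]
\end{prop}

A background of finite regularity couples all frequencies with polynomially small coefficients. An exponentially growing error could therefore overtake any given chain. We avoid this by working near the largest possible growth rate, where we can prove that growth continues once it has started.

\subsection{The Fastest Chains}
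For $|\zeta|\le1$, $y\in\R$ and $\kappa>0$ we define
\[
H(\zeta,y)=\frac\pi{2\nu}\sum_{m\ge1}(\p_z\theta_\infty)_m(y)\,\zeta^m,\qquad D_{\kappa,y}(\zeta)=1-\kappa^{-2}H(\zeta,y).
\]
The \emph{rate} of a zero $\zeta$ of $D_{\kappa,y}$ in the open unit disc is $\kappa\log(1/|\zeta|)$. Let $r_*$ be the supremum of all rates, over all $\kappa$ and $y$.

\begin{lemma}\label{lem:roots}
We have $0<r_*<\infty$. There are $\varepsilon\in(0,r_*/10)$, $\kappa_*>0$ and $y_*\in\R$ with the following properties.
\begin{enumerate}
\item For all $(\kappa,y)$ near $(\kappa_*,y_*)$ there is a zero with rate at least $r_*-\varepsilon/2$.
\item The Taylor coefficients of $1/D_{\kappa,y}$ at $0$ satisfy
\[
d_j=\sum_i\beta_i\zeta_i^{-j}+O\big(e^{j(r_*-3\varepsilon)/\kappa}\big),
\]
where the $\zeta_i$ are zeros in the open disc. The number of terms, the $\beta_i$ and the error constant are bounded uniformly for $y\in\R$ and $\kappa$ in compact subsets of $(0,\infty)$.
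\end{enumerate}
\end{lemma}
\begin{proof}
Rates are the values of $\sqrt H\log(1/|\zeta|)$ on the set where $H$ is real and positive. Since $\theta_\infty$ is real and $\p_z\theta_\infty\not\equiv0$, some $H(\cdot,y)$ is nonconstant. As $H(0,y)=0$, the open mapping theorem gives $r_*>0$. Since $|H|\lesssim|\zeta|\jb y^{-1}$, the set of $(\zeta,y)$ with rate at least $r$ is compact for every $r>0$. So $r_*$ is finite and attained, say at $(\kappa_*,y_*)$. For any $\varepsilon$, part (1) then follows from Rouch\'e's theorem.

We claim that $\p_\zeta H\neq0$ at every maximizer $(\zeta_0,y_0)$. Otherwise the set where $H(\cdot,y_0)$ is real contains at least four arcs leaving $\zeta_0$ at equal angles. Along one of them $|\zeta|$ decreases to first order, while $H$ changes only to second order. This would increase the rate, a contradiction. By compactness there is $\varepsilon$ such that $|\p_\zeta H|\gtrsim1$ at all zeros with rate at least $r_*-4\varepsilon$.

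For each $(\kappa,y)$ we pick $r'\in[r_*-4\varepsilon,r_*-3\varepsilon]$ such that $D_{\kappa,y}$ has no zero on $|\zeta|=e^{-r'/\kappa}$. The same $r'$ works for nearby parameters, and $D_{\kappa,y}\to1$ as $|y|\to\infty$. So we can arrange that $|D_{\kappa,y}|\gtrsim1$ on this circle uniformly. The zeros inside are simple, and their number is bounded by the argument principle. Moving the contour in Cauchy's formula for $d_j$ to this circle gives (2).
\end{proof}

We now choose the final data. A \emph{center} is a number $\bar\eta\in T^{3/10}\Z$, and we put $\bar k=\lfloor\bar\eta/T\rfloor$. Fix a real function $a_0$ with $\hat a_0\in C_c^\infty(-1,1)$ and $a_0(y_*)\ne0$. Let $\cA_T$ be the real span of
\[
a_0(y)\cos(\bar kz+\bar\eta y),\qquad \bar\eta/n^3\text{ close to }\kappa_*,\qquad \tfrac25\le\bar\eta/T-\bar k\le\tfrac35 .
\]
Here ``close'' refers to a fixed small interval inside the neighborhood from Lemma \ref{lem:roots}(1). Then $\dim\cA_T\gtrsim T^{6/5}$, and the standing assumptions on $a$ hold.

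We also choose the weight. For a large constant $A\ge2r_*$ let
\begin{gather*}
\Gamma(s)=(r_*-\varepsilon)s-\tfrac A2s^2,\qquad \delta=\frac\varepsilon{2A},\qquad T_0=(1-\delta)T,\\
\mu(t)=\exp\big(-n\Gamma(1-t/T)\big)\quad\text{for }T_0\le t\le T .
\end{gather*}
We extend $\mu$ by constants outside $[T_0,T]$. On $[T_0,T]$ we have $r_*/2\le n\mu'/\mu\le r_*$, so $\mu(T_0)\le e^{-r_*\delta n/2}$. From now on $X=X_\mu$.

\subsection{The Resonance Mechanism}
Fix $0<\kappa_-<\kappa_*/2$ and $\kappa_+>2\kappa_*$, and call $\{\kappa_-n^3\le\eta\le\kappa_+n^3\}$ the \emph{main strip}. Negative $\eta$ are covered by conjugation. Choose smooth cutoffs $\pi_{\bar\eta}$ at the scale $T^{3/10}$, supported in $|\eta-\bar\eta|<T^{3/10}$ and equal to $1$ for $|\eta-\bar\eta|\le1$, with $\sum\pi_{\bar\eta}^2=1$. We consider the centers whose cutoff meets the main strip. Let
\[
b(\xi)=\hat f\big(\min(T,t_\xi-\ell),\xi\big)
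\]
be the value of a mode after its resonance, in the backward direction of time. For $\bar k\le k\le k_+:=\lceil\bar\eta/T_0\rceil+1$, let $B_k(y)$ have the Fourier transform $\pi_{\bar\eta}\,b(k,\cdot)$, and put $B_k=0$ for other $k$. Let $\bar a(y)$ have the Fourier transform $\pi_{\bar\eta}\,\hat a(\bar k,\cdot)$. Finally, let
\[
c_m=(\p_zG)_m=e^{-im\Phi(T,y)}(\p_z\theta_\infty)_m,\qquad \gamma_k=\frac{\pi\bar\eta}{2\nu k^3}.
\]

\begin{lemma}\label{lem:rec}
For $\bar k\le k\le k_+$,
\begin{equation}\label{eq:rec}
B_k-\gamma_k\sum_{m\ge1}c_mB_{k-m}=1_{k=\bar k}\,\bar a+E_k,\qquad
\sum_{\bar\eta,k}\mu(\bar\eta/k)^2\|E_k\|^2\lesssim T^{-3/5}X^2 .
\end{equation}
\end{lemma}
\begin{proof}
For the modes in question $\gamma\approx1$, $k\approx\ell\approx n$, $J_\xi\subset(T/2,\infty)$, and $\mu\approx\mu(t_\xi)\approx\mu(\bar\eta/k)$ on $J_\xi$. We call a function of $\xi$ \emph{negligible} if its product with $\mu(t_\xi)$ is $O(T^{-3/10}X)$ in $L^2$.

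\step{Solving for $\chi$:} Let $\iota(t)$ be a smooth cutoff, supported in $J_\xi$ and equal to $1$ for $|\sigma|\le\ell/2$. By Lemma \ref{lem:elem}(3) and Proposition \ref{prop:upper} with $t_0=T/2$, the difference $b-\hat a$ equals $-ik\int^T\iota\hat\chi\,dt$ up to a negligible term. By \eqref{eq:chi},
\[
\nu p\hat\chi=p^{-1}\widehat{\{g,f\}}+\p_t\hat\chi-\hat\cR .
\]
The term $\cR$ is negligible, since $[\cR]_{T/2}\lesssim T^{-1/2}X$. In the term $\p_t\hat\chi$ we integrate by parts, using $\chi(T)=0$, and gain $|\p_t(\iota/p)|\lesssim k^{-2}$. Up to negligible terms,
\[
b-\hat a=-\frac{ik}\nu\int^T\iota\,p^{-2}\,\widehat{\{g,f\}}\,dt .
\]

\step{Simplifying the bracket:} Modes $\xi'$ of $f$ with $|\xi-\xi'|>T^{1/5}$ are negligible, by the decay of $\hat g$ and $\mu\|f\|\lesssim TX$. The other modes, which we call \emph{near}, satisfy $\mu|\hat f|\lesssim F^\sharp+Z^\sharp$. Since $k\eta\int p^{-2}\,dt\lesssim1$, errors of relative size $T^{-3/10}$ are negligible. We may therefore drop $g_yf_z$, replace $g$ by $G$ using Lemma \ref{lem:coeff}, and replace $\eta'$ by $\eta$. The bracket becomes $i\eta\,\widehat{G_zf}$, restricted to near modes.

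Let $t\in J_\xi$, $t\le T$, and let $\xi'=(k-m,\eta')$ be near with $m\neq0$. By Lemma \ref{lem:elem}(2), $t$ lies to the left of $J_{\xi'}$ if $m\ge1$, and to the right of it if $m\le-1$. By \eqref{eq:basic}, $\hat f(t,\xi')$ equals $b(\xi')$ in the first case and $\hat a(\xi')$ in the second, up to a negligible error. On the support of $\hat a$ we have $0.39\,T\le\eta'-k'T\le0.61\,T$, so there $J_{\xi'}$ lies to the right of $T$. Hence $\hat a(\xi')=0$ in the second case.

If $J_\xi\subset(0,T)$, then $\int\iota p^{-2}\,dt=\frac\pi2k^{-4}(1+O(n^{-3}))$. Up to negligible terms we obtain
\begin{equation}\label{eq:rec0}
b(\xi)=\hat a(\xi)+\frac{\pi\eta}{2\nu k^3}\sum_{m\ge1}\frac1{\sqrt{2\pi}}\int_{\text{near}}\hat c_m(\eta-\eta')\,b(k-m,\eta')\,d\eta' .
\end{equation}
If $J_\xi\not\subset(0,T)$, then $\eta-kT>-T/3$. All near modes with $m\ge1$ then satisfy $\eta'-k'T>0.61\,T$, so $b(\xi')=\hat a(\xi')=0$. The sum vanishes, and \eqref{eq:rec0} holds in this case too.

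\step{Localizing:} We multiply \eqref{eq:rec0} by $\pi_{\bar\eta}$ and replace $\eta$ by $\bar\eta$ in the prefactor. The cutoff may be moved under the integral, because
\[
\sum_{\bar\eta}|\pi_{\bar\eta}(\eta)-\pi_{\bar\eta}(\eta')|^2\lesssim T^{-3/5}|\eta-\eta'|^2 .
\]
On the support of $\pi_{\bar\eta}$, $b(k,\cdot)$ vanishes for $k<\bar k$, and $\hat a(k,\cdot)$ vanishes for $k\ne\bar k$. Finally, we remove the restriction to near modes. This is allowed by the decay of $\hat c_m$ and since $\mu(\bar\eta/k)\le\mu(\bar\eta/(k-m))$.
\end{proof}

\subsection{Norm Inflation in the Dual Equation}
\begin{proof}[Proof of Proposition \ref{prop:growth}]
Let $X_*=\mu(T_0)X_1$. It suffices to show that $\|a\|\lesssim X_*$.

\step{Reduction to the main strip:} The times $t\le T_0$ contribute at most $X_*$ to $X$. Let $t\ge T_0$ be an active time outside $J_\xi$, and apply \eqref{eq:basic} with $t'=T$ and $t_0=T_0$. The times with $|\sigma|\ge\ell/2$ contribute $O(T^{-1/2})$ to the norm of $Q$. The other times occur only if $t_\xi\approx T$ and $t\le t_\xi-\ell$. In that case $\ell\approx n\sqrt\gamma$ and $\gamma\approx(n^3/\eta)^2$, and they contribute
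\[
O\big(\gamma e^{-c\sqrt\gamma}+T^{-3/4}\big),
\]
with constants independent of $A$ and $\kappa_\pm$. This is as small as we like outside the main strip and its mirror image, if $\kappa_-$ is small and $\kappa_+$ is large.

In the main strip we compare $\hat f(t)$ with $\hat a$ if $J_\xi$ does not meet $[t,T]$, and with $b$ otherwise. For $s_\xi>T_0$, \eqref{eq:basic} and Lemma \ref{lem:elem}(4) give $\mu(s_\xi)|\hat f(s_\xi,\xi)|\lesssim T^{-3/4}Z^\sharp+\cT^\sharp_{T_0}+|\hat a|$. So \eqref{eq:hi} shows $\mu\|f_\hi\|\lesssim T^{-1/4}X+\|a\|$ on $[T_0,T]$. We can thus fix $\kappa_\pm$, independently of $A$, such that
\begin{equation}\label{eq:red}
X\lesssim\|a\|+X_*+\Big(\sum_{\bar\eta,k}\mu(\bar\eta/k)^2\|B_k\|^2\Big)^{1/2}.
\end{equation}
Also, by the definition of $X$ and $X_1$, the last term is $O(X)$, and $\sum_{\bar\eta,k}\|B_k\|^2\lesssim X_1^2$.

\step{Freezing the coefficients:} We fix $\bar\eta$ and $y$. For real $k\in[\bar k,k_+]$ let
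\[
s=1-\frac{\bar\eta}{kT},\qquad \phi(k)=n\Gamma(s),\qquad \kappa_k=(k^3/\bar\eta)^{1/2}\in[\kappa_-/2,2\kappa_+].
\]
Then $e^{-\phi(k)}\approx\mu(\bar\eta/k)$ and $\kappa_k\phi'(k)=\Gamma'(s)(1-s)^{1/2}$. By the choice of $\delta$,
\begin{equation}\label{eq:phi}
r_*-2\varepsilon\le\kappa_k\phi'(k)\le r_*-\tfrac34\varepsilon,\qquad \phi''\le-\frac{cA}n .
\end{equation}
In this step and the next, constants do not depend on $A$. Let $u_l=e^{-\phi(l)}|B_l|$ and $e_l=e^{-\phi(l)}|E_l|$.

For an integer $k\in[\bar k,k_+]$, the function $1-\gamma_k\sum_{m\ge1}c_m\zeta^m$ equals $D_{\kappa_k,y}$ up to a rotation of $\zeta$. So Lemma \ref{lem:roots} applies to it. Define
\[
S_l=B_l-\gamma_k\sum_{m\ge1}c_mB_{l-m},\qquad l\ge\bar k .
\]
Since $B$ has finite support, generating functions give
\begin{equation}\label{eq:gen}
B_k=\sum_{l\le k}d_{k-l}S_l,\qquad \sum_l\zeta^lS_l=0\quad\text{for each zero $\zeta$ in the open disc}.
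\end{equation}
We have $|\gamma_k-\gamma_l|\lesssim|k-l|/n$, and $\phi$ is increasing. Thus \eqref{eq:rec} yields
\begin{equation}\label{eq:S}
e^{-\phi(l)}|S_l|\lesssim1_{l=\bar k}|\bar a|+e_l+\frac{|k-l|}n\sum_{m\ge1}m^{-10}u_{l-m}\qquad(l\le k_+).
\end{equation}
For $l>k_+$ we only use $|S_l|\lesssim\|B\|_{\ell^2}$.

\step{The Carleman estimate:} We insert Lemma \ref{lem:roots}(2) into \eqref{eq:gen}, multiply by $e^{-\phi(k)}$, and consider the kernel acting on $e^{-\phi(l)}S_l$. By \eqref{eq:phi},
\[
\phi(l)-\phi(k)\le\phi'(k)(l-k)-cA(l-k)^2/n,
\]
with a smaller $c$. There are three kinds of terms.
\begin{itemize}
\item The error term in $d_{k-l}$ gives the kernel $O(e^{-c(k-l)})$.
\item If $\log(1/|\zeta_i|)\le\phi'(k)$, the kernel $|\zeta_i|^{l-k}e^{\phi(l)-\phi(k)}$ is at most $e^{-cA(l-k)^2/n}$ for $l\le k$.
\item If $\log(1/|\zeta_i|)>\phi'(k)$, we use \eqref{eq:gen} to replace $\sum_{l\le k}\zeta_i^{l-k}S_l$ by $-\sum_{l>k}\zeta_i^{l-k}S_l$. The same Gaussian bound then holds for $k<l\le k_+$. The terms $l>k_+$ form a geometric series and contribute $O(\mu(T_0)\|B\|_{\ell^2})$.
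\end{itemize}
The kernel $\mathcal K(j)=e^{-cAj^2/n}+e^{-c|j|}$ satisfies $\sum\mathcal K(j)\lesssim\sqrt n$ and $\sum|j|\mathcal K(j)/n\lesssim A^{-1}+n^{-1}$. There are $O(n)$ values of $k$. By \eqref{eq:S} and Young's inequality,
\[
\|u\|_{\ell^2}\lesssim\sqrt n\big(|\bar a|+\|e\|_{\ell^2}+\mu(T_0)\|B\|_{\ell^2}\big)+(A^{-1}+n^{-1})\|u\|_{\ell^2}.
\]
We fix $A$ so large that the last term is absorbed. Then we take the $L^2$ norm in $y$ and the $\ell^2$ norm in $\bar\eta$. Since $\sqrt n\,T^{-3/10}=n^{-1/10}\to0$, Lemma \ref{lem:rec} and \eqref{eq:red} give
\begin{equation}\label{eq:carl}
X\lesssim\sqrt n\,(\|a\|+X_*).
\end{equation}

\step{Starting the chain:} Let $\bar\eta$ be a center used in $\cA_T$, and let $y$ lie in a fixed small neighborhood of $y_*$. We freeze at $k=\bar k$, and note that $\kappa_{\bar k}=\bar\eta/n^3+o(1)$. By Lemma \ref{lem:roots}(1) there is a zero $\zeta$ with rate at least $r_*-\varepsilon/2$. By \eqref{eq:phi},
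\[
|\zeta|^{l-\bar k}e^{\phi(l)-\phi(\bar k)}\le e^{-c(l-\bar k)} .
\]
We solve the second identity in \eqref{eq:gen} for $S_{\bar k}=\bar a+E_{\bar k}$. Using \eqref{eq:S} for $l>\bar k$, we get
\[
|\bar a(y)|\lesssim\|e\|_{\ell^2}+n^{-1}\|u\|_{\ell^2}+\mu(T_0)\|B\|_{\ell^2}.
\]
Each $\bar a$ is a multiple of $a_0e^{i\bar\eta y}$, and $a_0(y_*)\neq0$. We integrate over these $y$, sum over $\bar\eta$, and use \eqref{eq:carl}:
\[
\|a\|\lesssim T^{-3/10}X+X_*\lesssim n^{-1/10}\|a\|+X_* .
\]
For large $T$ this gives $\|a\|\lesssim X_*\le e^{-r_*\delta n/2}X_1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
\begin{proof}
\step{Part (1):} By Propositions \ref{prop:persist} and \ref{prop:growth} there is $c>0$ such that
\begin{equation}\label{eq:final}
\|P\varphi\|\ge e^{2c\sqrt T}\|a\|
\end{equation}
whenever $T$ is large, $\vartheta$ is admissible and $a\in\cA_T$ satisfies \eqref{C1} and \eqref{C2}. Let $r=e^{-c\sqrt T}$. All $\vartheta\in\cV_T$ with $\|\vartheta\|\le r$ obey the bounds stated in the theorem, and lie in a bounded subset of the Schwartz space which is independent of $T$. Suppose that the conclusion fails for all of them. Then they are all admissible.

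Let $\mathcal C(\vartheta,a)\in\R^d$ collect the real linear functionals in \eqref{C1} and \eqref{C2}. Then $d\lesssim T^{11/10}$, so $d<\dim\cA_T$. On the sphere $\|\vartheta\|^2+\|a\|^2=r^2$ in $\cV_T\times\cA_T$ consider the map
\[
(\vartheta,a)\mapsto\big(\vartheta-P\varphi,\ \mathcal C(\vartheta,a)\big)\in\cV_T\times\R^d .
\]
It is continuous. It is also odd, because the dual solution is even in $\vartheta$ and linear in $a$. The dimension of the target does not exceed that of the sphere. By the Borsuk--Ulam theorem the map has a zero.

At this zero $a\neq0$, since otherwise $\vartheta=P\varphi=0$ as well. By \eqref{eq:final}, $\|\vartheta\|\ge e^{2c\sqrt T}\|a\|$, and in particular $\|\vartheta\|\ge r/2$. Now \eqref{eq:duality} gives
\[
2M\|a\|\ge(\delta\theta^\circ(T),a)=2(\vartheta,P\varphi)=2\|\vartheta\|^2\ge e^{c\sqrt T}\|a\| .
\]
For large $T$ this is a contradiction.

\step{Part (2):} Let $M=1/\epsilon$, and let $\theta_\ini$ be a positive multiple of $\cos(x)e^{-y^2}$ with $\|e^{|\xi|^{1/3}}\hat\theta_\ini\|\le\epsilon/2$. If $\theta_\ini\notin\cB_M$, we are done. Otherwise we apply (1) and choose $\lambda\le1$ with $\lambda C^{1/3}\le c/2$. Then $\|e^{\lambda|\xi|^{1/3}}\hat\vartheta\|\lesssim e^{-c\sqrt T/2}$, so $\theta_\ini+\vartheta$ has the desired properties for large $T$.

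\step{Part (3):} By continuous dependence and lower semicontinuity of the norm, $\cB_M\cap\cG_\Lambda$ is closed in $\cG_\Lambda$. Suppose that it has an interior point. This function has mean zero, so it attains its supremum at some point $(x_0,y_0)$. Adding a small positive multiple of $\cos(x-x_0)e^{-(y-y_0)^2}$, we obtain an interior point $\theta_\ini$ whose supremum is attained only there. Since $\Lambda(r)=o(r^{1/3})$, every seminorm of the function $\vartheta$ from (1) is at most $e^{-c\sqrt T+o(\sqrt T)}$. Hence $\theta_\ini+\vartheta\to\theta_\ini$ in $\cG_\Lambda$, although $\theta_\ini+\vartheta\notin\cB_M$. This is a contradiction.

By Baire's theorem, the complement of $\bigcup_{M\in\mathbb N}\cB_M$ is a dense $G_\delta$ subset of $\cG_\Lambda$. For such data $\theta^\circ$ is unbounded in $H^{100}$. By Lemma \ref{lem:MSZ}, \eqref{eq:MSZ} fails. By Lemma \ref{lem:decay}(2) with $N=110$, $\omega^\circ$ is unbounded in $H^{109}$, and hence in $H^{110}$. Finally, suppose that $\|\theta^\circ\|_{H^N}\lesssim\jb t^{N/440}$ for some $N\ge110$. Interpolation with the conserved $L^2$ norm gives $\|\theta^\circ\|_{H^{110}}\lesssim\jb t^{1/4}$. By Lemma \ref{lem:decay}(1), $\omega^\circ$ is then bounded in $H^{109}$, which we have just excluded.
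\end{proof}

\end{document}
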